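\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.5in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bN}{\mathbb N}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\VN}{\operatorname{VN}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SU}{\operatorname{SU}}
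\newcommand{\st}{\operatorname{st}}
\newcommand{\supp}{\operatorname{supp}}

\title[Multipliers of Fourier algebras]{Multipliers of Fourier algebras and automatic complete boundedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  The Fourier algebra of a locally compact group $G$ is a weak product of $L^2(G)$ with itself.
  We show that if $G$ has no open abelian subgroup, then every multiplier of the Fourier algebra is completely bounded,
  with equality of norms. The same conclusion therefore holds for all connected groups, which extends a theorem of Losert
  on $\SL_2(\bR)$. Among linear groups, we determine exactly those for which it fails.
  We also treat Fourier multipliers on non-commutative $L^p$ spaces.
  The proof turns a multiplier into a bimodule map over a $C^*$-algebra generated by infinitesimal group elements,
  and shows that this algebra detects the relevant matrix norms.
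\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a locally compact group, and let $\lambda$ denote its left regular representation on $L^2(G)$.
Eymard's Fourier algebra \cite{Eymard64} is
\begin{equation*}
  A(G) = \Big\{ w = \sum_{i=1}^\infty \langle \lambda(\cdot) f_i, g_i \rangle : \sum_{i=1}^\infty \|f_i\|_2 \, \|g_i\|_2 < \infty \Big\},
\end{equation*}
where $\|w\|_{A(G)}$ is the infimum of the sums on the right. Thus $A(G)$ is a weak product of $L^2(G)$ with itself,
formed with convolution in place of pointwise multiplication. It is the predual of the von Neumann algebra $\VN(G) = \lambda(G)''$,
and in particular an operator space.

A function $\varphi: G \to \bC$ is a \emph{multiplier} if $\varphi \cdot A(G) \subset A(G)$.
The multipliers form a Banach algebra $MA(G)$ under the operator norm. Those that act completely boundedly
form a subalgebra $M_{cb}A(G)$, which was introduced by de Canni\`ere and Haagerup \cite{DCH85}
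and coincides with the algebra of Herz--Schur multipliers \cite{BF84}.
The smaller algebra is much better understood. Its elements have a Hilbert space factorization, and it is the one used to define
weak amenability \cite{CH89}. One would therefore like to know when the two algebras differ.

\begin{quest}
  \label{quest:main}
  For which groups $G$ is $MA(G) = M_{cb}A(G)$? Does equality hold whenever $G$ is connected?
\end{quest}

If $G$ is amenable, then both algebras are the Fourier--Stieltjes algebra of $G$.
Bo\.zejko \cite{Bozejko81} showed that they differ for the free group $\bF_2$; radial examples appear in \cite{HSS10}.
For semisimple Lie groups with finite centre, multipliers that are bi-invariant under a maximal compact subgroup are completely bounded
\cite[Proposition 1.6]{CH89}, because they can be studied on an amenable subgroup.
The closest earlier result is due to Losert, who announced that $MA(G) = M_{cb}A(G)$ for $G = \SL_2(\bR)$; see \cite{BF14}, where this theorem is applied.
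We know of no earlier answer for groups such as $\SL_3(\bR)$, $\operatorname{Sp}(n,1)$ or $\SL_2(\bQ_p)$.

Here we answer the second part of Question \ref{quest:main} affirmatively, and we settle the first part
for all groups without open abelian subgroups and for all linear groups.
The method comes from work of Clou\^atre and Hartz \cite{CH21} on weak products of complete Nevanlinna--Pick spaces.
They observe that the adjoint of a multiplier of such a weak product is a bimodule map on Hankel operators.
The norm of a matrix of Hankel operators can be recovered by multiplying it on both sides by contractive rows and columns
from the algebras that act. Consequently the adjoint is completely bounded, and dilation theory yields a factorization of the multiplier.
For bimodules over $C^*$-algebras, this norming principle goes back to Smith \cite{Smith91}; see also \cite{PSS00}.

In our setting, $\VN(G)$ takes the place of the Hankel operators. The adjoint of a multiplier $\varphi$ sends $\lambda(s)$ to $\varphi(s)\lambda(s)$,
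and in general it is not a bimodule map over any subalgebra other than the scalars.
However, $\varphi$ is continuous, so the adjoint almost commutes with translations by elements close to the identity.
In an ultrapower of $\VN(G)$, it becomes an exact bimodule map over the $C^*$-algebra $\cN$ generated by the infinitesimal translations.
Our task is to show that $\cN$ is large enough for the norming argument.

The \emph{quasi-centre} $Q(G)$ is the normal subgroup of all elements of $G$ whose centralizer is open.
It contains every open abelian subgroup, so it is open whenever such a subgroup exists.
We prove the following.

\begin{thm}
  \label{thm:main}
  Let $G$ be a locally compact group such that either
  \begin{enumerate}[label=\normalfont{(\alph*)}]
    \item $G$ has no open abelian subgroup, or
    \item $G$ has an open abelian subgroup and $Q(G)$ is amenable.
  \end{enumerate}
  Then for $\varphi: G \to \bC$, these three conditions are equivalent.
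  \begin{enumerate}[label=\normalfont{(\roman*)}]
    \item Multiplication by $\varphi$ is a contraction on $A(G)$.
    \item Multiplication by $\varphi$ is a complete contraction on $A(G)$.
    \item There are continuous maps $\xi, \eta$ from $G$ into the closed unit ball of a Hilbert space
      such that $\varphi(t^{-1}s) = \langle \xi(s), \eta(t) \rangle$ for all $s,t \in G$.
  \end{enumerate}
  In other words, $MA(G) = M_{cb}A(G)$ isometrically.
\end{thm}

Conditions (ii) and (iii) are known to be equivalent for every group (Theorem \ref{thm:HS}), and (ii) trivially implies (i).
What is new is the implication (i) $\Rightarrow$ (ii). It is proved in Proposition \ref{prop:automatic},
after the norming property has been established in Lemma \ref{lem:norming}.

Condition (a) holds for $\SL_n(k)$, where $n \ge 2$ and $k$ is any local field,
for the automorphism group of a regular tree of finite degree at least $3$,
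and for every group whose identity component is not abelian.
An example satisfying (b) is $\bR^2 \rtimes \SL_2(\bZ)$, whose quasi-centre is $\bR^2$.
Recall that $G$ is almost connected if its quotient by the identity component is compact.

\begin{cor}
  \label{cor:connected}
  If $G$ is almost connected, then $MA(G) = M_{cb}A(G)$ isometrically.
\end{cor}

\begin{proof}
  Suppose that (a) fails. An open abelian subgroup contains the identity component, and hence has finite index.
  Then $G$ is amenable, and so is its open subgroup $Q(G)$. Thus (b) holds.
\end{proof}

Bo\.zejko's example carries over to any group with an open subgroup of the form $\bF_2 \times U$, where $\bF_2$ is discrete and $U$ is abelian
(Proposition \ref{prop:obstruction}). For linear groups there is no other obstruction.

\begin{cor}
  \label{cor:linear}
  Let $G$ be a locally compact group that embeds, as an abstract group, into $\GL_n(k)$ for some field $k$.
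  Then $MA(G) = M_{cb}A(G)$ if and only if $G$ has no open subgroup isomorphic to $\bF_2 \times U$ with $U$ abelian.
  In that case the norms agree.
\end{cor}

\begin{proof}
  Necessity is Proposition \ref{prop:obstruction}.
  For sufficiency, suppose that neither (a) nor (b) holds. Then $Q(G)$ is not amenable, so it has a finitely generated subgroup
  that is not virtually solvable. By the Tits alternative \cite{Tits72}, $Q(G)$ contains a copy of $\bF_2$.
  Intersecting an open abelian subgroup with the centralizers of the two generators, we find an open abelian subgroup $U$ that commutes with $\bF_2$.
  Since $\bF_2$ has trivial centre, $\bF_2 \cap U = \{e\}$. Hence $\bF_2 U$ is an open subgroup isomorphic to $\bF_2 \times U$.
\end{proof}

The second half of this proof also shows precisely what we leave undecided in Question \ref{quest:main}:
groups with an open abelian subgroup whose quasi-centre is non-amenable but does not contain $\bF_2$.
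These include the non-amenable discrete groups without free subgroups.

In the last section we adapt the argument to the non-commutative $L^p$ spaces of a unimodular group without open abelian subgroups.
There, a Fourier multiplier that is merely bounded gives rise to a completely bounded Schur multiplier (Theorem \ref{thm:Lp}).
For amenable groups such as $\SU(2)$ or the Heisenberg group, it follows that bounded Fourier multipliers with continuous symbols are completely bounded.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $G$ is a locally compact Hausdorff group with identity $e$.

\subsection{Multipliers and duality}

The duality between $A(G)$ and $\VN(G)$ pairs $\lambda(s)$ with evaluation at $s$.
Every $\varphi \in MA(G)$ is bounded and continuous. The adjoint of multiplication by $\varphi$ is a map
\begin{equation*}
  M_\varphi^\dagger: \VN(G) \to \VN(G), \qquad M_\varphi^\dagger(\lambda(s)) = \varphi(s) \lambda(s),
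\end{equation*}
of norm $\|\varphi\|_{MA(G)}$. Multiplication by $\varphi$ is completely contractive if and only if $M_\varphi^\dagger$ is.
See \cite{DCH85} for these facts.

We use the following standard description of completely bounded multipliers;
see \cite{BF84}, \cite[Section 0]{CH89} and \cite{Haagerup16}.
Jolissaint \cite{Jolissaint92} derived the factorization from the dilation theorem for completely bounded maps.

\begin{thm}
  \label{thm:HS}
  For a continuous function $\varphi$ on any locally compact group $G$, conditions \textup{(ii)} and \textup{(iii)} of Theorem \ref{thm:main}
  are each equivalent to the requirement that
  \begin{equation}
    \label{eqn:schur}
    \big\| [\varphi(s t^{-1}) c_{s t}]_{s,t \in F} \big\| \le \big\| [c_{s t}]_{s,t \in F} \big\|
  \end{equation}
  for every finite set $F \subset G$ and every scalar matrix $[c_{st}]_{s,t \in F}$.
\end{thm}

\subsection{Infinitesimal translations}
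\label{ss:infinitesimal}

Let $I$ be the set of neighbourhoods of $e$. Fix an ultrafilter $\cU$ on $I$ that contains $\{V \in I: V \subset W\}$ for each $W \in I$.
Let $\Gamma$ be the group of all families $g = (g_V)_{V \in I}$ in $G$ that converge along $\cU$,
where two families are identified if they agree on a set in $\cU$. We give $\Gamma$ the discrete topology.
The limit defines a homomorphism $\st: \Gamma \to G$, and we put
\begin{equation*}
  N = \ker (\st).
\end{equation*}
Any family with $g_V \in V$ for all $V$ defines an element of $N$.
The constant families form a copy of $G$ in $\Gamma$, and $N \cap G = \{e\}$.

Let $\cM$ be the $C^*$-algebra of bounded families $(x_V)_{V \in I}$ in $\VN(G)$, modulo those with $\lim_\cU \|x_V\| = 0$.
For $g \in \Gamma$, let $u_g \in \cM$ be the class of $(\lambda(g_V))$. Then $g \mapsto u_g$ is a unitary representation of $\Gamma$. Define
\begin{equation*}
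  \cC = C^*(u_g : g \in \Gamma) \quad \text{ and } \quad \cN = C^*(u_g : g \in N).
\end{equation*}
As $N$ is normal in $\Gamma$, conjugation by $u_s$ is an automorphism of $\cN$ for each $s \in G$.

For each $V \in I$, choose a unit vector in $L^2(G)$ supported in $V$, and let $\tau_0$ be the weak-$*$ limit along $\cU$
of the corresponding vector states on $\VN(G)$. If $s \ne e$, then $sV \cap V = \emptyset$ for all small $V$, so $\tau_0(\lambda(s)) = 0$.
Define a state on $\cM$ by $\tau((x_V)) = \lim_\cU \tau_0(x_V)$. Then $\tau(u_g) = 0$ for all $g \in \Gamma \setminus \{e\}$.
The GNS representation of $\tau|_\cC$ is therefore a surjective $*$-homomorphism
\begin{equation*}
  \rho: \cC \to C^*_r(\Gamma), \qquad \rho(u_g) = \lambda_\Gamma(g),
\end{equation*}
where $\lambda_\Gamma$ is the regular representation of $\Gamma$. It carries $\tau$ to the canonical trace.

The next lemma supplies the bimodule structure.

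\begin{lem}
  \label{lem:bimodule}
  For each $\varphi \in MA(G)$, there is a linear map $\Phi: \cM \to \cM$ with $\|\Phi\| \le \|\varphi\|_{MA(G)}$ such that
  \begin{equation*}
    \Phi(a u_s b) = \varphi(s) \, a u_s b \quad (a,b \in \cN, \ s \in G).
  \end{equation*}
\end{lem}

\begin{proof}
  Let $\Phi$ apply $M_\varphi^\dagger$ in each coordinate. For $g \in \Gamma$, the element $\Phi(u_g)$ is the class of $(\varphi(g_V) \lambda(g_V))$.
  Since $\varphi$ is continuous, this class is $\varphi(\st g) u_g$.
  If $g,g' \in N$, then $\st(g s g') = s$, which gives the formula for $a = u_g$ and $b = u_{g'}$.
  The general case follows by linearity and continuity.
\end{proof}

\section{Proof of the main result}
\label{sec:proof}

A finite family $(a_i)$ in a $C^*$-algebra is called a \emph{row contraction} if $\| \sum_i a_i a_i^* \| \le 1$.

\subsection{Infinitesimal rows can be almost isometric on given vectors}

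We begin with a general fact about pure states.

\begin{lem}
  \label{lem:pure}
  Let $\omega_1, \ldots, \omega_n$ be pure states on a unital $C^*$-algebra $\cA$.
  Assume that their GNS representations all have dimension at least $n$, or that they are distinct characters.
  Then for each $\varepsilon > 0$ there is a row contraction $(a_i)_{i=1}^n$ in $\cA$ with $\omega_i(a_i^* a_i) > 1 - \varepsilon$ for all $i$.
\end{lem}

\begin{proof}
  Choose pairwise inequivalent irreducible representations of $\cA$ on spaces $\cK_1, \ldots, \cK_r$
  so that each $\omega_i$ is implemented by a unit vector $\zeta_i$ in one of these spaces.
  Their direct sum $\pi$ satisfies $\pi(\cA)'' = \bigoplus_j B(\cK_j)$.
  Under either assumption, the number of indices $i$ with $\zeta_i \in \cK_j$ is at most $\dim \cK_j$.
  Hence there are orthonormal vectors $\eta_1, \ldots, \eta_n$ such that $\eta_i$ and $\zeta_i$ lie in the same summand.
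  The operators $A_i = \langle \cdot, \zeta_i \rangle \eta_i$ form a row contraction in $\pi(\cA)''$, and $\|A_i \zeta_i\| = 1$.

  Consider the $n \times n$ matrix whose first row is $(A_i)$ and whose other rows vanish.
  By Kaplansky's density theorem, it is a strong limit of images of contractions in $M_n(\cA)$.
  The first row of a sufficiently good approximant has the required property.
\end{proof}

In case (a) we need irreducible representations of $\cN$ of large dimension. We detect them with the standard polynomial,
following Kaplansky's treatment of groups with representations of bounded degree \cite{Kaplansky49}.
The next lemma is the local version of his argument that we require.

\begin{lem}
  \label{lem:permutation}
  Suppose that $G$ has no open abelian subgroup, and let $m \ge 2$.
  Every neighbourhood $V$ of $e$ contains elements $x_1, \ldots, x_m$ such that
  \begin{equation*}
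    x_{\sigma(1)} \cdots x_{\sigma(m)} \ne x_1 \cdots x_m
  \end{equation*}
  for every permutation $\sigma$ other than the identity.
\end{lem}

\begin{proof}
  Fix such a $\sigma$, and let $Z_\sigma \subset G^m$ be the closed set on which the two products agree.
  A finite union of closed sets with empty interior cannot contain $V^m$, so it is enough to show that $Z_\sigma$ has empty interior.

  Suppose that $Z_\sigma$ contains a product $V_1 \times \cdots \times V_m$ of non-empty open sets.
  Let $j$ be the least index with $\sigma(j) \ne j$, and put $k = \sigma(j)$, so that $k > j$.
  Cancel the first $j-1$ factors, and freeze all variables other than $x = x_j$ and $y = x_k$.
  We obtain $a,b,c,d \in G$ with
  \begin{equation*}
    x a y b = y c x d \quad (x \in V_j, \ y \in V_k).
  \end{equation*}
  Thus $y^{-1} (x a) y = c x d b^{-1}$ does not depend on $y \in V_k$.
  It follows that every element of $V_j a$ commutes with every element of $V_k V_k^{-1}$.
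  These two sets generate open subgroups that commute with each other. Their intersection is an open abelian subgroup, contrary to assumption.
\end{proof}

In case (b), the algebra $\cN$ is commutative, and we use instead that $G/Q(G)$ moves its characters.
Both cases lead to the following statement.

\begin{prop}
  \label{prop:rows}
  Let $G$ be as in Theorem \ref{thm:main}. Put $H = \{e\}$ in case \textup{(a)} and $H = Q(G)$ in case \textup{(b)}.
  Let $s_1, \ldots, s_n \in G$, and in case \textup{(b)} assume that the cosets $s_i H$ are distinct.
  Then there is a state $\omega$ on $\cC$ with the following properties.
  \begin{enumerate}[label=\normalfont{(\arabic*)}]
    \item It factors through $\rho$, and $\omega(u_h) = 1$ for all $h \in H$.
    \item For each $\varepsilon > 0$ there is a row contraction $(a_i)_{i=1}^n$ in $\cN$ with
      \begin{equation*}
        \omega( u_{s_i}^* a_i^* a_i u_{s_i} ) > 1 - \varepsilon \quad (1 \le i \le n).
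      \end{equation*}
  \end{enumerate}
\end{prop}

\begin{proof}
  It suffices to find $\omega$ satisfying (1) such that Lemma \ref{lem:pure} applies to the states
  $\omega_i(a) = \omega(u_{s_i}^* a u_{s_i})$ on $\cN$.

  \emph{Case \textup{(a)}.} Let $m = n^2 + 1$. Applying Lemma \ref{lem:permutation} to each $V \in I$, we obtain $g_1, \ldots, g_m \in N$
  whose product differs from all of its non-trivial rearrangements. Hence
  \begin{equation*}
    x = \sum_\sigma \operatorname{sgn}(\sigma) \, \lambda_\Gamma(g_{\sigma(1)}) \cdots \lambda_\Gamma(g_{\sigma(m)})
  \end{equation*}
  is a non-zero element of $\rho(\cN)$. Choose an irreducible representation $\pi$ of $\rho(\cN)$ with $\pi(x) \neq 0$.
  As $\pi(x)$ is an alternating multilinear expression in the $m$ operators $\pi(\lambda_\Gamma(g_j))$, these operators are linearly independent.
  So $\pi$ has dimension greater than $n$.
  Extend a vector state of $\pi$ to a state on $C^*_r(\Gamma)$, and let $\omega$ be its composition with $\rho$.
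  Each $\omega_i$ differs from $\omega|_\cN$ by an automorphism of $\cN$. It is therefore pure, with GNS representation of dimension greater than $n$.

  \emph{Case \textup{(b)}.} Since $G$ has an open abelian subgroup, $N$ is abelian.
  By the definition of $Q(G)$, the groups $H$ and $N$ commute, so $NH \cong N \times H$.

  We claim that $NH$ is amenable as a discrete group. Let $H_0$ be a finitely generated subgroup of $H$.
  It commutes with some open abelian subgroup $U$. The open subgroup $H_0 U$ of $H$ is amenable,
  and hence so is its discrete quotient $H_0 U / U \cong H_0 / (H_0 \cap U)$.
  Since $H_0 \cap U$ is abelian, $H_0$ is amenable as a discrete group, and the claim follows.

  Let $s \in G \setminus H$. The continuous map $x \mapsto s^{-1} x s x^{-1}$ takes infinitely many values on every neighbourhood of $e$.
  Indeed, otherwise it would be constant near $e$, and $s$ would lie in $Q(G)$.
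  Consequently the subgroup
  \begin{equation*}
    N_s = \{ s^{-1} g s g^{-1} : g \in N \}
  \end{equation*}
  of $N$ is infinite. Its annihilator in the compact group $\widehat N$ has infinite index, and so has Haar measure zero.
  We may therefore choose $\chi \in \widehat N$ that is non-trivial on $N_s$ for all $s = s_i^{-1} s_j$ with $i \ne j$.
  This means that the characters $g \mapsto \chi(s_i^{-1} g s_i)$ of $N$ are distinct.

  By amenability, the character $g h \mapsto \chi(g)$ of $NH$ defines a character of $C^*_r(NH) \subset C^*_r(\Gamma)$.
  Extend it to a state on $C^*_r(\Gamma)$, and let $\omega$ be its composition with $\rho$.
  Then (1) holds, and $\omega_1, \ldots, \omega_n$ are distinct characters of $\cN$.
\end{proof}

\subsection{Bounded multipliers are Herz--Schur multipliers}

We now prove the norming property. It plays the role of the norming lemma in \cite[Section 3.2]{CH21}.
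The approximate factorization \eqref{eqn:factor} below replaces the theorem of Jury and Martin \cite{JM19} that is used there.

\begin{lem}
  \label{lem:norming}
  Let $G$ be as in Theorem \ref{thm:main}, let $F \subset G$ be finite and let $c = [c_{st}]_{s,t \in F}$ be a scalar matrix. Then
  \begin{equation*}
    \|c\| = \sup \Big\| \sum_{s,t \in F} c_{st} \, b_s u_{s t^{-1}} d_t^* \Big\|,
  \end{equation*}
  where $(b_s)_{s \in F}$ and $(d_t)_{t \in F}$ range over all row contractions in $\cN$.
\end{lem}

\begin{proof}
  The sum is the product of the row $(b_s u_s)$, the matrix $c \otimes 1$ and the adjoint of the row $(d_t u_t)$.
  Its norm is therefore at most $\|c\|$.

  For the other inequality, let $H$ be as in Proposition \ref{prop:rows}, and let $s_1 H, \ldots, s_n H$ be the distinct cosets that meet $F$.
  Fix $\varepsilon > 0$, and take $\omega$ and $(a_i)$ from that proposition.
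  Let $\pi: \cC \to B(\cK)$ be the GNS representation of $\omega$, with cyclic unit vector $\zeta$, and put $\zeta_i = \pi(u_{s_i}) \zeta$.
  By (1), we have $\pi(u_t) \zeta = \zeta_i$ whenever $t \in s_i H$.

  We claim that for every unit vector $\alpha \in \ell^2(F)$, there are a row contraction $(d_t)$ in $\cN$ and $\theta \in \cK$ with $\|\theta\| \le 1$ and
  \begin{equation}
    \label{eqn:factor}
    \sum_{t \in F} \big\| \pi(d_t)^* \theta - \alpha_t \pi(u_t) \zeta \big\|^2 \le n \varepsilon.
  \end{equation}
  Let $R = [\pi(a_1) \ \cdots \ \pi(a_n)]: \cK^n \to \cK$, and let $z_i \in \cK^n$ have $\zeta_i$ in position $i$ and zeros elsewhere.
  Since $0 \le 1 - R^* R \le 1$, property (2) gives
  \begin{equation*}
    \| (1 - R^* R) z_i \|^2 \le \langle (1 - R^* R) z_i, z_i \rangle < \varepsilon.
  \end{equation*}
  Let $\gamma_i$ be the norm of the restriction of $\alpha$ to $F \cap s_i H$. Then $z = \sum_i \gamma_i z_i$ is a unit vector,
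  and $\|(1 - R^* R) z\|^2 \le n \varepsilon$. For $\theta = R z$, this reads
  \begin{equation*}
    \sum_{i=1}^n \| \pi(a_i)^* \theta - \gamma_i \zeta_i \|^2 \le n \varepsilon.
  \end{equation*}
  For $t \in F \cap s_i H$, put $d_t = \overline{\alpha_t} \gamma_i^{-1} a_i$, or $d_t = 0$ if $\gamma_i = 0$.
  Then $\sum_t d_t d_t^* \le \sum_i a_i a_i^* \le 1$, and \eqref{eqn:factor} follows.

  Let $\beta \in \ell^2(F)$ be another unit vector, and let $(b_s)$ and $\theta'$ be obtained from the claim applied to $\beta$.
  The operator $X = [c_{st} \pi(u_{s t^{-1}})]$ on $\cK^F$ is unitarily equivalent to $c \otimes 1$, and
  \begin{equation*}
    \big\langle X (\alpha_t \pi(u_t) \zeta)_t, (\beta_s \pi(u_s) \zeta)_s \big\rangle = \langle c \alpha, \beta \rangle.
  \end{equation*}
  Replace the two vectors on the left by $(\pi(d_t)^* \theta)_t$ and $(\pi(b_s)^* \theta')_s$, which have norm at most $1$.
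  By \eqref{eqn:factor}, we obtain
  \begin{equation*}
    |\langle c \alpha, \beta \rangle| \le \Big| \Big\langle \pi \Big( \sum_{s,t} c_{st} \, b_s u_{s t^{-1}} d_t^* \Big) \theta, \theta' \Big\rangle \Big|
    + 2 \sqrt{n \varepsilon} \, \|c\|.
  \end{equation*}
  As $\alpha$, $\beta$ and $\varepsilon$ were arbitrary, the supremum is at least $\|c\|$.
\end{proof}

Combining the norming property with the bimodule property gives the implication (i) $\Rightarrow$ (ii), and so finishes the proof of Theorem \ref{thm:main}.

\begin{prop}
  \label{prop:automatic}
  Let $G$ be as in Theorem \ref{thm:main}. If $\|\varphi\|_{MA(G)} \le 1$, then multiplication by $\varphi$ is a complete contraction on $A(G)$.
\end{prop}

\begin{proof}
  Let $\Phi$ be the contraction from Lemma \ref{lem:bimodule}, let $F \subset G$ be finite and let $c = [c_{st}]_{s,t \in F}$.
  We apply Lemma \ref{lem:norming} first to $[\varphi(st^{-1}) c_{st}]$ and then to $c$:
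  \begin{align*}
    \| [\varphi(s t^{-1}) c_{st}] \|
    &= \sup \Big\| \Phi \Big( \sum_{s,t} c_{st} \, b_s u_{s t^{-1}} d_t^* \Big) \Big\| \\
    &\le \sup \Big\| \sum_{s,t} c_{st} \, b_s u_{s t^{-1}} d_t^* \Big\| = \|c\|.
  \end{align*}
  Thus \eqref{eqn:schur} holds, and Theorem \ref{thm:HS} applies.
\end{proof}

\begin{rem}
  De Canni\`ere and Haagerup \cite[Theorem 1.6]{DCH85} proved that $\varphi$ is completely bounded if and only if
  $\varphi \otimes 1$ is a multiplier of $A(G \times \SU(2))$. The second factor contributes matrices of every size.
  In case (a), the proof above finds these matrices near the identity of $G$ itself.
\end{rem}

\subsection{Free groups in the quasi-centre are an obstruction}

It remains to prove the statement that was used in Corollary \ref{cor:linear}.

\begin{prop}
  \label{prop:obstruction}
  If $G$ has an open subgroup $G_1 \cong \bF_2 \times U$, where $\bF_2$ is discrete and $U$ is abelian, then $MA(G) \ne M_{cb}A(G)$.
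\end{prop}

\begin{proof}
  By \cite{Bozejko81}, there is $\psi \in MA(\bF_2)$ that is not completely bounded.
  The Fourier transform in the second variable identifies $A(G_1)$ with $L^1(\widehat U; A(\bF_2))$, so $\psi \otimes 1 \in MA(G_1)$.
  Since $G_1$ is open, restriction maps $A(G)$ into $A(G_1)$, and extension by zero maps $A(G_1)$ into $A(G)$ \cite{Eymard64}.
  Hence the extension $\varphi$ of $\psi \otimes 1$ by zero lies in $MA(G)$.
  Theorem \ref{thm:HS}, applied to $\bF_2$, shows that no positive multiple of $\varphi$ satisfies \eqref{eqn:schur}.
  So $\varphi$ is not completely bounded.
\end{proof}

\section{Multipliers on non-commutative \texorpdfstring{$L^p$}{Lp} spaces}
\label{sec:Lp}

From now on $G$ is unimodular and $2 \le p < \infty$; exponents $1 < p < 2$ reduce to these by duality.
We write $\|\cdot\|_p$ for the $L^p$ norm on $\VN(G)$ given by the Plancherel trace, for the Schatten norm on $M_n$,
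and for the $L^p$ norm on $M_n(\VN(G))$ given by the product trace.
For $f \in C_c(G)$, let $\lambda(f) = \int f(s) \lambda(s) \, ds$. The Hausdorff--Young inequality \cite{Kunze58} states that
$\|\lambda(f)\|_p \le \|f\|_{p'}$.

For a continuous function $\varphi$ on $G$, let $\|\varphi\|_{(p)}$ be the least constant $C \in [0,\infty]$ such that
\begin{equation*}
  \| \lambda(\varphi f) \|_p \le C \| \lambda(f) \|_p \quad (f \in C_c(G)).
\end{equation*}
Allowing matrices of all sizes with entries in $C_c(G)$ defines the completely bounded norm $\|\varphi\|_{(p),cb}$.
Interpolation between $L^2$ and $L^\infty$ gives $\|w\|_{(p)} \le \|w\|_{A(G)}$ for $w \in A(G)$.

\subsection{Bounded Fourier multipliers transfer to Schur multipliers}

The transference theorems of Neuwirth and Ricard \cite{NR11} and of Caspers and de la Salle \cite{CS15}
bound the Schur multiplier with symbol $\varphi(st^{-1})$ in terms of $\|\varphi\|_{(p),cb}$.
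In case (a), the ordinary norm suffices.

\begin{thm}
  \label{thm:Lp}
  Let $G$ be a unimodular group with no open abelian subgroup, and let $\varphi: G \to \bC$ be continuous with $\|\varphi\|_{(p)} < \infty$. Then
  \begin{equation*}
    \big\| [\varphi(s_i s_j^{-1}) c_{ij}] \big\|_p \le \|\varphi\|_{(p)} \|c\|_p
  \end{equation*}
  for all $n \in \bN$, all $c = [c_{ij}] \in M_n$ and all $s_1, \ldots, s_n \in G$, repetitions being allowed.
\end{thm}

As in \cite{CS15} and in the de Leeuw theorems of \cite{CPPR15}, we test $\varphi$ on functions with small support.
The first lemma replaces Lemma \ref{lem:bimodule}.

\begin{lem}
  \label{lem:local}
  Suppose that $\varphi$ agrees near $s \in G$ with an element of $A(G)$.
  For each $\delta > 0$ there is a neighbourhood $W$ of $s$ such that
  \begin{equation*}
    \| \lambda(\varphi f) - \varphi(s) \lambda(f) \|_r \le \delta \|\lambda(f)\|_r
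  \end{equation*}
  whenever $2 \le r < \infty$ and $f \in C_c(G)$ is supported in $W$.
\end{lem}

\begin{proof}
  Let $v \in A(G)$ agree with $\varphi - \varphi(s)$ near $s$.
  Singletons are sets of spectral synthesis for $A(G)$ \cite{Eymard64}. Since $v(s) = 0$, this means that there is $v' \in A(G)$
  vanishing near $s$ with $\|v - v'\|_{A(G)} \le \delta$.
  On some neighbourhood $W$ of $s$ we have $\varphi - \varphi(s) = v - v'$, and $\|v - v'\|_{(r)} \le \delta$.
\end{proof}

The second lemma replaces Lemma \ref{lem:norming}. It produces approximate matrix units supported near prescribed points.

\begin{lem}
  \label{lem:units}
  Suppose that $G$ has no open abelian subgroup. Let $s_1, \ldots, s_n \in G$, let $\delta > 0$ and let $W$ be a neighbourhood of $e$.
  Then there are $f_{ij} \in C_c(G)$, supported in $W s_i s_j^{-1}$, such that
  \begin{equation*}
    (1 - \delta) \|c\|_p \le \Big\| \sum_{i,j=1}^n c_{ij} \lambda(f_{ij}) \Big\|_p \le \|c\|_p \quad (c \in M_n).
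  \end{equation*}
\end{lem}

\begin{proof}
  Choose $L \in \bN$ with $8 n / \sqrt{L} \le \delta$, and a symmetric neighbourhood $W_0$ of $e$ with
  $W_0 s_i W_0^4 s_j^{-1} W_0 \subset W s_i s_j^{-1}$ for all $i,j$.

  \emph{Step 1: a row contraction in $\VN(G)$.}
  Apply Proposition \ref{prop:rows} with $\varepsilon = 1/(2L)$.
  After a small perturbation, we may assume that each $a_i$ is a finite linear combination of the $u_g$ with $g \in N$, and that $\|\sum_i a_i a_i^*\| < 1$.
  The positive element
  \begin{equation*}
    h = \frac{1}{n} \sum_{i=1}^n u_{s_i}^* a_i^* a_i u_{s_i}
  \end{equation*}
  is also such a combination. Since $\omega$ factors through $\rho$, we have $\|\rho(h)\| > 1 - \varepsilon$, and hence $\|\rho(h^L)\| > 1/2$.
  The canonical trace on $C^*_r(\Gamma)$ is faithful, so $\tau(h^{Lk})^{1/k} \to \|\rho(h^L)\|$ as $k \to \infty$.
  Fix $k$ with $\tau(h^{Lk}) > 2^{1-k}$.

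  Represent each $a_i$ by the corresponding family of linear combinations of the $\lambda(g_V)$, and evaluate at one index $V$.
  This yields operators $A_i \in \VN(G)$ and
  \begin{equation*}
    T = \frac{1}{n} \sum_{i=1}^n \lambda(s_i)^* A_i^* A_i \lambda(s_i).
  \end{equation*}
  For all $V$ in some set belonging to $\cU$, the family $(A_i)$ is a row contraction, $\tau_0(T^{Lk}) > 2^{1-k}$,
  and the operators $A_i$ and $T, T^2, \ldots, T^{Lk}$ lie in the linear span of $\lambda(W_0)$.
  Fix such an index. Note that $0 \le T \le 1$.

  \emph{Step 2: an element of $L^{2p}$ that $T^L$ does not shrink much.}
  The operator $T^{Lk} - \tau_0(T^{Lk}) 1$ lies in the span of $\lambda(E)$ for a finite set $E \subset G \setminus \{e\}$.
  Choose $v \in A(G)$ that vanishes near $E$ and satisfies $\|v\|_{A(G)} = v(e) = 1$;
  a normalized positive definite function with small support will do.
  Let $f \in C_c(G)$ be non-zero and supported in $W_0$. By Lemma \ref{lem:local}, if the support of $f$ is a small enough neighbourhood of $e$, then
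  $\|\lambda(v f)\|_{2p} \ge \frac12 \|\lambda(f)\|_{2p}$, and $v$ vanishes on $E \cdot \supp f$.
  In that case $M_v^\dagger(T^{Lk} \lambda(f)) = \tau_0(T^{Lk}) \lambda(v f)$, so that
  \begin{equation*}
    \| T^{Lk} \lambda(f) \|_{2p} \ge \tau_0(T^{Lk}) \|\lambda(v f)\|_{2p} > 2^{-k} \|\lambda(f)\|_{2p}.
  \end{equation*}
  Consequently, for some $0 \le l < k$, the element $z = T^{Ll} \lambda(f)$ satisfies $\|T^L z\|_{2p} > \frac12 \|z\|_{2p}$.
  Rescale $f$ so that $\|T^L z\|_{2p} = 1$, and put $y = T^L z z^* T^L$. Then
  \begin{equation*}
    \|y\|_p = 1 \quad \text{ and } \quad \|z z^*\|_p \le 4.
  \end{equation*}
  Moreover, $y$ is the image under $\lambda$ of a function in $C_c(G)$ supported in $W_0^4$. Hence the formula
  \begin{equation*}
    \lambda(f_{ij}) = A_i \lambda(s_i) \, y \, \lambda(s_j)^* A_j^*
  \end{equation*}
  defines functions $f_{ij} \in C_c(G)$ supported in $W s_i s_j^{-1}$.

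  \emph{Step 3: the norm estimates.}
  Let $R$ be the contractive row with entries $A_i \lambda(s_i)$. Then
  \begin{equation*}
    \sum_{i,j} c_{ij} \lambda(f_{ij}) = R (c \otimes y) R^*,
  \end{equation*}
  and the upper bound follows from $\|c \otimes y\|_p = \|c\|_p$.

  The matrix $D = 1 - R^* R$ is a positive contraction whose diagonal entries add up to $n(1 - T)$.
  The norm of a positive operator matrix is at most the sum of the norms of its diagonal entries. Therefore
  \begin{equation*}
    \| D (1 \otimes T^L) \|^2 \le \sum_{i=1}^n \| T^L D_{ii} T^L \| \le n^2 \| T^{2L} (1 - T) \| \le \frac{n^2}{L}.
  \end{equation*}
  Since $c \otimes y = (1 \otimes T^L)(c \otimes z z^*)(1 \otimes T^L)$,
  both $D (c \otimes y)$ and $(c \otimes y) D$ have $L^p$ norm at most $4 n L^{-1/2} \|c\|_p$.
  Finally,
  \begin{equation*}
    c \otimes y = R^* R (c \otimes y) R^* R + D (c \otimes y) + R^* R (c \otimes y) D,
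  \end{equation*}
  so $\|c\|_p \le \| R (c \otimes y) R^* \|_p + \delta \|c\|_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
  Assume first that $\varphi$ agrees near each point with an element of $A(G)$, and let $\delta > 0$.
  Choose a neighbourhood $W$ of $e$ so that the estimate in Lemma \ref{lem:local} holds at each point $s_i s_j^{-1}$
  for functions supported in $W s_i s_j^{-1}$. Take $f_{ij}$ from Lemma \ref{lem:units}, and note that $\|\lambda(f_{ij})\|_p \le 1$. Then
  \begin{align*}
    (1 - \delta) \big\| [\varphi(s_i s_j^{-1}) c_{ij}] \big\|_p
    &\le \Big\| \sum_{i,j} \varphi(s_i s_j^{-1}) c_{ij} \lambda(f_{ij}) \Big\|_p \\
    &\le \Big\| \lambda \Big( \varphi \sum_{i,j} c_{ij} f_{ij} \Big) \Big\|_p + \delta \sum_{i,j} |c_{ij}| \\
    &\le \|\varphi\|_{(p)} \|c\|_p + \delta \sum_{i,j} |c_{ij}|.
  \end{align*}
  Letting $\delta \to 0$ proves the theorem for such $\varphi$.

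  In general, let $(e_\alpha)$ be an approximate identity of probability densities in $C_c(G)$ with shrinking supports, and put $\varphi_\alpha = e_\alpha * \varphi$.
  Left translation of a symbol does not change $\|\cdot\|_{(p)}$, so $\|\varphi_\alpha\|_{(p)} \le \|\varphi\|_{(p)}$.
  On any compact set, $\varphi_\alpha$ agrees with an element of $C_c(G) * C_c(G) \subset A(G)$.
  Since $\varphi_\alpha \to \varphi$ uniformly on compact sets, the first part gives the result.
\end{proof}

\subsection{Amenable groups}

On an infinite abelian group, there are bounded Fourier multipliers on $L^p$, $p \ne 2$, that are not completely bounded \cite{Arhancet12}.
Amenable groups without open abelian subgroups behave differently.

\begin{cor}
  Let $G$ be second countable, unimodular and amenable, and suppose that it has no open abelian subgroup.
  Then $\|\varphi\|_{(p),cb} = \|\varphi\|_{(p)}$ for every continuous $\varphi: G \to \bC$.
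\end{cor}

\begin{proof}
  We may assume that $\|\varphi\|_{(p)} \le 1$. Suppose first that $\varphi \in A(G)$.
  Repeating each point in Theorem \ref{thm:Lp}, we see that on every finite subset of $G$,
  the symbol $\varphi(st^{-1})$ is a completely contractive Schur multiplier of the Schatten $p$-class.
  As the symbol is continuous, the same is true on $S^p(L^2(G))$ by \cite[Theorem 1.19]{LS11}.
  For amenable $G$ and $\varphi \in M_{cb}A(G)$, the completely bounded norm of this Schur multiplier equals $\|\varphi\|_{(p),cb}$ \cite{CS15}.
  Hence $\|\varphi\|_{(p),cb} \le 1$.

  For general $\varphi$, amenability provides compactly supported functions $v_\beta$ in the unit ball of $A(G)$ that tend to $1$ uniformly on compact sets.
  With $\varphi_\alpha$ as in the previous proof, the functions $v_\beta \varphi_\alpha$ belong to $A(G)$ and satisfy $\|v_\beta \varphi_\alpha\|_{(p)} \le 1$.
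  By the first part, $\|v_\beta \varphi_\alpha\|_{(p),cb} \le 1$.
  These functions tend to $\varphi$ uniformly on compact sets, so by the Hausdorff--Young inequality,
  $\lambda(v_\beta \varphi_\alpha f) \to \lambda(\varphi f)$ in $L^p$ for each $f \in C_c(G)$.
  Therefore $\|\varphi\|_{(p),cb} \le 1$.
\end{proof}

\end{document}
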